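# Percolation Thresholds for Smooth Gaussian Fields in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the homological percolation thresholds of isotropic Gaussian fields as the dimension $d$ grows. For covariance $\xi(|x-y|^2/2)$, giant $k$-cycles appear at level $\frac12\mathsf{ALG}\cdot h_k+o(\sqrt d)$ whenever $k$ and $d-k$ both diverge. Here $h_k$ is the $k$-th zero of the expected Euler characteristic, and $\mathsf{ALG}=\int_0^\infty\sqrt{\xi''}$ is the analogue of the algorithmic threshold of a spherical spin glass. The Euler characteristic prediction of Bobrowski and Skraba is therefore asymptotically correct for the Bargmann–Fock field, and for no other field in our class. We also show that the ordinary critical level has order $\sqrt d$, including for monochromatic random waves. The proof runs an incremental optimization algorithm from all points of a cycle at once.

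**Contents.** 1. Introduction. 2. Achieving Level $\mathsf{ALG}$. 3. Extensions. A. Tree Estimates.

## 1 Introduction

Let $f$ be a smooth stationary Gaussian field on $\mathbb R^d$. As $\ell$ decreases, the excursion set $\{f\ge\ell\}$ acquires an unbounded component at a critical level $\ell_c$. Finiteness of $\ell_c$ goes back to Molchanov and Stepanov [MS83]. For the Bargmann–Fock field, $\ell_c=0$ in the plane [RV20] and $\ell_c>0$ when $d\ge3$ [DRRV23]. The growth of the critical level with $d$ is known for the discrete Gaussian free field [DR15]. To our knowledge, even its order was unknown for smooth fields.

This transition is the first of $d-1$. On a large torus, the excursion set successively captures the homology of degrees $1,2,\dots,d-1$, a phenomenon called *homological percolation* [BS20, BS22, DKS20]. Physicists have long estimated percolation thresholds by zeros of the expected Euler characteristic [NMW08]. Bobrowski and Skraba [BS20] found numerically, for $d=2,3,4$, that the $d-1$ zeros of this curve approximate the $d-1$ homological thresholds. We know of no proof of such a statement, apart from cases forced by symmetry in the middle degree.

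We answer this question in high dimension by determining the thresholds to leading order. The answer comes from optimization algorithms for spin glasses, and it differs in general from the Euler characteristic prediction. The same method gives the order of $\ell_c$.

### 1.1 Problem Description

Fix a probability measure $\nu$ on an interval $[s_-,s_+]\subset(0,\infty)$, and set
$$\xi(t)=\int e^{-st}\,\nu(ds).$$
Let $f$ be the smooth centered Gaussian field on $\mathbb R^d$ with
$$\mathbb E f(x)f(y)=\xi(|x-y|^2/2).$$
By Schoenberg's theorem, every continuous radial covariance that is valid in all dimensions is a mixture of this kind. Our only restriction is on the support of $\nu$. A point mass $\nu$ gives the **Bargmann–Fock field**, up to scaling. Define
$$\ell_c=\sup\{\ell:\ \mathbb P[\{f\ge\ell\}\text{ has an unbounded component}]>0\}.$$

On $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, let $f_L$ be the field with covariance $\sum_{m\in\mathbb Z^d}\xi(|x-y+Lm|^2/2)$. Inclusion induces a map of integer homology groups
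$$\iota_k(\ell):H_k(\{f_L\ge\ell\})\to H_k(\mathbb T_L).$$
A cycle with nonzero image is called **giant**.

**Definition 1.1.** For $1\le k\le d-1$, the homological percolation thresholds are
$$\ell_k^-=\sup\Big\{\ell:\lim_{L\to\infty}\mathbb P[\iota_k(\ell)\text{ is onto}]=1\Big\},\qquad
\ell_k^+=\inf\Big\{\ell:\lim_{L\to\infty}\mathbb P[\iota_k(\ell)=0]=1\Big\}.$$

Clearly $\ell_k^-\le\ell_k^+$. The limit $L\to\infty$ is taken with $d$ fixed.

For a smooth stationary field of unit variance on the torus, the expected Euler characteristic of the excursion set is a multiple of $\mathrm{He}_{d-1}(\ell)e^{-\ell^2/2}$ [AT07]. Let $h_1>\dots>h_{d-1}$ be the zeros of this Hermite polynomial. The prediction of [BS20] is that $\ell_k^\pm\approx h_k$.

Let $\gamma:[0,1]\to[-2,2]$ be the upper quantile function of the semicircle law:
$$\frac1{2\pi}\int_{\gamma(\alpha)}^2\sqrt{4-u^2}\,du=\alpha.$$
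It is continuous and decreasing, with $\gamma(1-\alpha)=-\gamma(\alpha)$. Classically, $h_k=(\gamma(k/d)+o(1))\sqrt d$ uniformly in $k$.

### 1.2 The Value $\mathsf{ALG}$

For a spherical spin glass with mixture $\xi$ and no external field, incremental algorithms reach energy $\int_0^1\sqrt{\xi''}$ [Sub21, AMS21]. For even mixtures, Lipschitz algorithms cannot do better [HS21]. The corresponding quantity here is
$$\mathsf{ALG}=\int_0^\infty\sqrt{\xi''(t)}\,dt.$$
It is unchanged by rescaling space. Our main result expresses the homological thresholds in terms of it.

**Theorem 1.** *For every $\varepsilon>0$ there are $k_0,d_0$, depending on $\varepsilon$ and $\nu$, such that for $d\ge d_0$,*
$$\ell_k^-\ge\big(\tfrac12\mathsf{ALG}\,\gamma(k/d)-\varepsilon\big)\sqrt d\qquad\text{for }1\le k\le d-k_0,$$
$$\ell_k^+\le\big(\tfrac12\mathsf{ALG}\,\gamma(k/d)+\varepsilon\big)\sqrt d\qquad\text{for }k_0\le k\le d-1.$$
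*In particular, $\ell_k^\pm=\frac12\mathsf{ALG}\cdot h_k+o(\sqrt d)$ whenever $\min(k,d-k)\to\infty$.*

**Corollary 1.2.** *Suppose $\min(k,d-k)\to\infty$ and $k/d\to\alpha\ne1/2$. Then $\ell_k^\pm/h_k\to\mathsf{ALG}/2\ge1$. The limit equals $1$ if and only if $\nu$ is a point mass.*

*Proof.* By Minkowski's inequality,
$$\mathsf{ALG}=\int_0^\infty\|se^{-st/2}\|_{L^2(\nu)}\,dt\ge\Big\|\int_0^\infty se^{-st/2}\,dt\Big\|_{L^2(\nu)}=2.$$
Equality requires the functions $s\mapsto se^{-st/2}$ to be proportional in $L^2(\nu)$. This happens exactly when $\nu$ is a point mass. ∎

Our second result concerns ordinary percolation. The **monochromatic random wave** is the stationary Gaussian field whose spectral measure is the uniform probability measure on a sphere centered at the origin.

**Theorem 2.** *There is a universal constant $C_*$ for which the following hold.*

*(a) For every $\nu$,*
$$\mathsf{ALG}\le\liminf_{d\to\infty}\frac{\ell_c}{\sqrt d}\le\limsup_{d\to\infty}\frac{\ell_c}{\sqrt d}\le C_*\,\mathsf{ALG}.$$

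*(b) For the scale-free spectrum $\nu(ds)=ds/(\kappa s)$ on $[1,e^\kappa]$, we have $\mathsf{ALG}\ge\sqrt\kappa$ and $\limsup_d\ell_c/\sqrt d\le\sqrt\kappa+C_*$. So the lower bound in (a) is asymptotically sharp as $\kappa\to\infty$.*

*(c) For the monochromatic random wave, $(2-o(1))\sqrt d\le\ell_c\le C_*\sqrt d$ as $d\to\infty$.*

We do not determine the leading constant of $\ell_c$ for a fixed $\nu$, or that of $\ell_k^\pm$ when $k$ or $d-k$ is bounded. The picture of threshold energies in [KL96] suggests that $\ell_c\sim2\sqrt d$ for the Bargmann–Fock field. We prove the lower bound in this statement.

The proof shares its incremental approach with the algorithm of Huang and Sellke [HS23], which builds on [Sub21, Mon19, AMS21]. That algorithm reaches $\mathsf{ALG}$ through many small increments. Its branching version injects external Gaussian vectors into the increments, and concentration of measure makes exponentially many runs succeed together.

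We index our runs by the points of a $k$-cycle, and take the increments in the Hessian form of Subag [Sub21]. An external Gaussian vector selects a branch continuously along the cycle. This is possible as soon as more than $k$ directions are available at each point, so the cycle rises at a rate set by the $k$-th Hessian eigenvalue. Applying the same algorithm to $-f$ in degree $d-k$ then gives the matching upper bound.

Three other ingredients are borrowed. Duality for giant cycles appears in [BS22, DKS20]. The random matrix description of Hessians of isotropic fields is used in [Fyo04, BD07]. The binary trees of Subsection 2.2 follow Sznitman's renormalization scheme, in the form given by Ráth [Rát15].

### 1.3 Notations

We write $\mathbb X$ for either $\mathbb R^d$ or $\mathbb T_L$, and $|x-y|$ for its distance. Balls are closed. Eigenvalues are ordered as $\lambda_1\ge\dots\ge\lambda_d$, and $|\cdot|_F$ is the Frobenius norm. Unless stated otherwise, constants $c,C$ depend only on $s_-$ and $s_+$.

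A GOE matrix $G$ is centered Gaussian with $\mathbb EG_{ij}G_{kl}=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. The semicircle law and the convergence of the extreme eigenvalues [AGZ10] give
$$\max_{j\le d}\big|\lambda_j(G)/\sqrt d-\gamma(j/d)\big|\to0\quad\text{in probability}.\tag{1.1}$$
We also use Gaussian concentration, Dudley's entropy bound and the Sudakov–Fernique inequality in their standard forms [AT07].

## 2 Achieving Level $\mathsf{ALG}$

In this section we prove Theorem 1 and the lower bound in Theorem 2(a). The construction has two stages. The first finds a cycle that avoids the rare places where the field is atypical. The second raises that cycle to the required level.

### 2.1 The Extended Field

Let $F$ be the smooth centered Gaussian field on $[0,\infty)\times\mathbb R^d$ with
$$\mathbb EF(t,x)F(t',x')=\xi\big(t+t'+|x-x'|^2/2\big).$$
This is a covariance because it is a mixture of the kernels $e^{-st}e^{-st'}e^{-s|x-x'|^2/2}$. On the torus we periodize it in $x-x'$. In both cases $F(0,\cdot)$ is the field of interest.

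One can think of $F(t,x)$ as the average of the field over a sphere of radius $\sqrt{2t}$ around $x$, taken in many new orthogonal directions. It is the value that an incremental algorithm would obtain by making all its remaining steps at random. Put
$$H(t,x)=\nabla_x^2F(t,x)-\partial_tF(t,x)\,I,\qquad\sigma(t)=\sqrt{\xi''(2t)}.$$
The function $\sigma$ is decreasing, and
$$\sigma(t)\le s_+e^{-s_-t},\qquad\int_0^\infty\sigma(t)\,dt=\tfrac12\mathsf{ALG}.\tag{2.1}$$

Fix $\tau\ge0$. To each point $y$ we attach two families of Gaussian variables:
$$\mathcal L_1(y)=\big\{e^{s_-t}\nabla^jF(t,x)[u_1,\dots,u_j]:\ 0\le j\le3,\ t\in[0,\tau],\ |x-y|\le5,\ |u_i|\le1\big\},$$
$$\mathcal L_2(y)=\big\{\langle A,H(t,y)\rangle:\ t\in[0,\tau],\ A=A^{\mathsf T},\ |A|_F\le1\big\}.$$
Here $\nabla$ acts on all $d+1$ variables. Let $\Gamma(y)=\sup_{Z\in\mathcal L_1(y)}|Z|$.

**Lemma 2.1.** *The following hold on $\mathbb R^d$.*

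*(a) For $i\in\{1,2\}$, $Z\in\mathcal L_i(y)$ and $Z'\in\mathcal L_i(y')$,*
$$|\mathbb EZZ'|\le\frac{C}{1+|y-y'|}.\tag{2.2}$$

*(b) $\mathbb E\Gamma(y)\le C\sqrt{d+\log(1+\tau)}$.*

*(c) $H(t,y)$ has the law of $\sigma(t)G$, where $G$ is a GOE matrix.*

*On $\mathbb T_L$, with $d,\tau$ fixed and $L$ large, (a) holds for $|y-y'|\le L/4$, and (b) holds as stated. The law of $H(t,y)$ converges to that in (c) as $L\to\infty$.*

*Proof.* Write $r=x-x'$. Take at most eight derivatives of $e^{-s(t+t'+|r|^2/2)}$ in unit directions. The result is bounded by $C(1+|r|)^8e^{-s(t+t'+|r|^2/2)}$, with no dependence on $d$. Integrating over $\nu$ proves (a) for $i=1$, even with the bound $Ce^{-c|y-y'|^2}$.

The same estimate shows that the variables in $\mathcal L_1(y)$ are bounded in $L^2$ and are $C$-Lipschitz in $L^2$ as functions of $(t,x,u_1,\dots,u_j)$. The parameter set has an $\eta$-net of size $(1+\tau)(C/\eta)^{Cd}$ for $\eta\le1$. Dudley's bound gives (b).

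On the component of the covariance with parameter $s$, the operator defining $H$ acts as $\nabla_x^2+sI$. Direct differentiation, with $r=y-y'$, gives
$$\mathbb E\langle A,H(t,y)\rangle\langle B,H(t',y')\rangle
=\int s^2e^{-s(t+t'+|r|^2/2)}\Big(2\langle A,B\rangle-4s\,r^{\mathsf T}ABr+s^2(r^{\mathsf T}Ar)(r^{\mathsf T}Br)\Big)\nu(ds).$$
This is at most $Ce^{-c|r|^2}$ in absolute value when $|A|_F,|B|_F\le1$, which proves (a) for $i=2$. Taking $r=0$ and $t=t'$ gives $2\xi''(2t)\langle A,B\rangle$, which proves (c).

On the torus, periodization changes each of these covariances by at most $C_de^{-cL^2}$ for points within distance $L/4$. This proves the last assertions. ∎

### 2.2 Sparsity of Large Deviations

In infinite volume every local anomaly occurs somewhere. We need to know that anomalies do not form large connected sets, with constants independent of $d$.

Fix $R\ge1$ and set $\rho_m=20^mR$. Let $\mathcal N_m$ be a maximal $\rho_m$-separated subset of $\mathbb X$, so that every point is within $\rho_m$ of $\mathcal N_m$.

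**Definition 2.2.** A **tree of height $n$** is a complete binary tree whose vertices at height $m$ are points of $\mathcal N_m$. The root has height $n$, and the $2^n$ leaves have height $0$. The children $x',x''$ of a vertex $x$ at height $m$ must satisfy
$$|x'-x|\le3\rho_m,\qquad|x''-x|\le3\rho_m,\qquad|x'-x''|\ge0.9\rho_m.$$
On the torus we require $\rho_n\le L/100$.

Summing a geometric series shows that
$$\text{every descendant of a vertex at height }m\text{ lies within }\tfrac{60}{19}\rho_m\text{ of it.}\tag{2.3}$$

**Proposition 2.3.** *(a) Let $\mathcal C$ be connected with diameter greater than $4\rho_n$, and let $x\in\mathcal N_n$ be within $\rho_n$ of a point of $\mathcal C$. Then there is a tree rooted at $x$ in which every leaf is within $R$ of a point of $\mathcal C$.*

*(b) Let $\mathcal Y$ be $\rho$-separated, where $0<\rho\le R$. Suppose each $y\in\mathcal Y$ is assigned families $\mathcal L_1(y),\mathcal L_2(y)$, all jointly centered Gaussian, satisfying (2.2). On the torus this is required only at distances up to $L/4$. Let $U(y)$ be a function of $\mathcal L_1(y)\cup\mathcal L_2(y)$ that is $1$-Lipschitz in the supremum norm, with $\mathbb EU(y)\le A$.*

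*Fix a root in $\mathcal N_n$. With probability at least $1-e^{-d2^n}$, every tree with this root, and every choice of points $y_v\in\mathcal Y$ within $2R$ of its leaves $v$, satisfy*
$$2^{-n}\sum_vU(y_v)\le A+C\sqrt{d\log(2R/\rho)}.$$
*Here $C$ depends only on the constant in (2.2).*

The proof is given in Appendix A.

### 2.3 Stage I: Finding a Safe Cycle

Fix a small step size $\delta\in(0,1/2)$, and set
$$N=\Big\lceil\frac{2\log(1/\delta)}{s_-\delta^2}\Big\rceil,\qquad\tau=\frac{N\delta^2}2,\qquad t_i=\tau-\frac{i\delta^2}2,\qquad R=N\delta+3.$$
Thus $t_N=0$ and $e^{-s_-\tau}\le\delta$. For the rest of this section, $d$ is large depending on $\delta$, and $L$ is large depending on $d$.

Let $\mathcal G_i$ be the closed set of symmetric matrices $B$ with
$$\big|\lambda_j(B)-\sigma(t_i)\gamma(j/d)\sqrt d\big|\le\delta\sqrt d\qquad\text{for all }j.$$
By (1.1) and Lemma 2.1(c),
$$\mathbb P[H(t_i,y)\in\mathcal G_i]\ge1/2\qquad(0\le i\le N).\tag{2.4}$$
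Let $\mathcal Y$ be a maximal $\delta$-separated set. For $y\in\mathcal Y$ define
$$U(y)=\max\Big\{\Gamma(y),\ \max_{i\le N}\operatorname{dist}_F\big(H(t_i,y),\mathcal G_i\big)\Big\}.$$
This is a $1$-Lipschitz function of $\mathcal L_1(y)\cup\mathcal L_2(y)$.

Each distance in the definition has median zero, by (2.4), and is $C$-subgaussian by concentration. The maximum of these distances therefore has expectation at most $C\sqrt{\log(N+2)}$. Together with Lemma 2.1(b), this gives $\mathbb EU(y)\le C\sqrt d$.

Since $\log(2R/\delta)\le C\log(1/\delta)$, we can choose $M$ with
$$1\le M\le C\sqrt{\log(1/\delta)}$$
such that the bound in Proposition 2.3(b), with $\rho=\delta$, is at most $M\sqrt d$.

Call $y\in\mathcal Y$ **bad** if $U(y)>M\sqrt d$. Call a point of $\mathbb X$ **safe** if its distance from every bad point exceeds $R-2$. Let $\mathcal B$ be the union of the balls of radius $R$ around the bad points.

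**Lemma 2.4.** *(a) On $\mathbb T_L$, the following holds with probability tending to $1$ as $L\to\infty$. For each $1\le k\le d-1$, there are a finite simplicial complex $X$ of dimension at most $k$ and a Lipschitz map $\pi:X\to\mathbb T_L$ with safe values, such that $\pi_*:H_k(X)\to H_k(\mathbb T_L)$ is onto.*

*(b) On $\mathbb R^d$, almost surely there is an unbounded Lipschitz path of safe points.*

*Proof.* Suppose a connected subset of $\mathcal B$ has diameter greater than $4\rho_n$ and has a point within $\rho_n$ of $x\in\mathcal N_n$. Proposition 2.3(a) gives a tree rooted at $x$ whose leaves are all within $2R$ of bad points. By Proposition 2.3(b), for fixed $x$ this event has probability at most $e^{-d2^n}$.

(a) Take the largest $n$ with $\rho_n\le L/100$. Then $|\mathcal N_n|\le C^d$, while $n\to\infty$ as $L\to\infty$. So with probability tending to $1$, each component of $\mathcal B$ has diameter at most $L/25$.

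On this event each component lies in a contractible ball. Hence the restriction map $H^j(\mathbb T_L)\to H^j(\mathcal B)$ is zero for $j\ge1$. Consider the exact sequence
$$H_k(\mathbb T_L\setminus\mathcal B)\to H_k(\mathbb T_L)\to H_k(\mathbb T_L,\mathbb T_L\setminus\mathcal B).$$
The set $\mathcal B$ is a finite union of balls, so it is compact and locally contractible. Poincaré–Lefschetz duality [Hat02, Theorem 3.44] identifies the second arrow with the restriction $H^{d-k}(\mathbb T_L)\to H^{d-k}(\mathcal B)$, which is zero. Therefore the first arrow is onto.

Choose finitely many cycles in the open set $\mathbb T_L\setminus\mathcal B$ that generate $H_k(\mathbb T_L)$. In a sufficiently fine triangulation, they lie in a subcomplex disjoint from $\mathcal B$. Let $X$ be the $k$-skeleton of that subcomplex and $\pi$ its inclusion.

(b) There are at most $C^d$ points of $\mathcal N_n$ in $B(0,101\rho_n)$. By Borel–Cantelli, almost surely for all large $n$, every connected subset of $\mathcal B$ meeting $B(0,100\rho_n)$ has diameter at most $4\rho_n$. Choosing $n$ with $5\rho_n<r\le100\rho_n$ shows that a connected subset of $\mathcal B$ at large distance $r$ from the origin has diameter less than $r$.

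Tile a coordinate plane by closed unit squares. Call a square closed off if it contains an unsafe point. Such a square is contained in $\mathcal B$.

Suppose there is no infinite edge-adjacent path of squares that are not closed off. By planar duality, every box around the origin is then surrounded by a circuit of closed-off squares, in which consecutive squares share at least a corner. The union of this circuit is a connected subset of $\mathcal B$ whose diameter is at least its distance from the origin. This is a contradiction for large boxes. So the infinite path exists, and we join the centers of its squares. ∎

### 2.4 Stage II: Raising the Cycle

At each step we need an ascent direction at every point of the cycle, chosen continuously. The next lemma, a standard general position argument, supplies these directions from one external Gaussian vector.

**Lemma 2.5.** *Let $X$ be a countable, locally finite simplicial complex of dimension at most $k$. Let $A$ be a locally Lipschitz map from $X$ to the symmetric $d\times d$ matrices, with $\lambda_{k+1}(A(\omega))>b$ for every $\omega$. Then there is a locally Lipschitz map $v:X\to\mathbb S^{d-1}$ with $v(\omega)^{\mathsf T}A(\omega)v(\omega)\ge b$ for every $\omega$.*

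*Proof.* The positive part $P(\omega)=(A(\omega)-bI)_+$ is locally Lipschitz and has rank at least $k+1$. Let $u$ be a standard Gaussian vector. We claim that almost surely $P(\omega)u\ne0$ for all $\omega$.

Cover $X$ by countably many subsets of simplices, on each of which a fixed $(k+1)\times(k+1)$ minor of $P$ is bounded away from zero. On such a subset, the equation $P(\omega)u=0$ expresses $k+1$ coordinates of $u$ as a locally Lipschitz function of $\omega$ and the other $d-k-1$ coordinates. The exceptional vectors $u$ thus lie in countably many Lipschitz images of subsets of $\mathbb R^{d-1}$. They form a null set, which proves the claim.

Set $v=Pu/|Pu|$. This vector lies in the span of the eigenvectors of $A$ with eigenvalues above $b$. ∎

Put $k_0=\lfloor M^2/\delta^2\rfloor+2$.

**Proposition 2.6.** *Let $1\le k\le d-k_0$, and let $X$ be as in Lemma 2.5. Let $\pi_0:X\to\mathbb X$ be locally Lipschitz with safe values. Then $\pi_0$ is homotopic to a map $\pi_N$ such that $|\pi_N-\pi_0|\le R$ and*
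$$F(0,\pi_N(\omega))\ge\Big(\tfrac12\mathsf{ALG}\,\gamma(k/d)-C\delta\log^{3/2}(1/\delta)\Big)\sqrt d\qquad\text{for all }\omega\in X.$$

*Proof.* We construct maps
$$\pi_{i+1}=\pi_i+\delta v_i,\qquad0\le i<N,$$
where $v_i:X\to\mathbb S^{d-1}$ is locally Lipschitz. Consecutive maps are homotopic along straight segments.

Every point $x=\pi_i(\omega)$ is within $N\delta=R-3$ of a safe point. Hence any $y\in\mathcal Y$ with $|x-y|\le\delta$ is not bad. Fix such a $y$. Since $\Gamma(y)\le M\sqrt d$, all derivatives of $F$ of order at most three have norm at most $e^{-s_-t}M\sqrt d$ on $[0,\tau]\times B(y,5)$.

*Available directions.* Choose $B\in\mathcal G_i$ with $|H(t_i,y)-B|_F\le M\sqrt d$. The Hoffman–Wielandt inequality gives
$$\sum_j\big(\lambda_j(H(t_i,y))-\lambda_j(B)\big)^2\le M^2d.$$
So at most $k_0-2$ of these differences exceed $\delta\sqrt d$ in absolute value. One of the $k_0-1$ indices $k+2,\dots,k+k_0$ is therefore not exceptional. It follows that
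$$\lambda_{k+2}(H(t_i,y))\ge\Big(\sigma(t_i)\gamma\big(\tfrac{k+k_0}d\big)-2\delta\Big)\sqrt d\ge\big(\sigma(t_i)\gamma(k/d)-3\delta\big)\sqrt d.$$
The last step uses uniform continuity of $\gamma$ and holds for large $d$, uniformly in $k$.

The derivative bounds give $\|H(t_i,x)-H(t_i,y)\|_{\rm op}\le2\delta M\sqrt d$. Therefore
$$\lambda_{k+2}(H(t_i,x))>b_i:=\big(\sigma(t_i)\gamma(k/d)-6\delta M\big)\sqrt d.$$

*Choice of the increment.* Let $g=\nabla_xF(t_i,x)$ and $A=H(t_i,x)-gg^{\mathsf T}$. By interlacing, $\lambda_{k+1}(A)>b_i$. The matrix $A$ is a locally Lipschitz function of $\omega$, so Lemma 2.5 provides $v=v_i(\omega)$ with
$$v^{\mathsf T}H(t_i,x)v\ge b_i+\langle g,v\rangle^2.$$
In particular $\langle g,v\rangle^2\le\|H(t_i,x)\|_{\rm op}+|b_i|\le CM\sqrt d$. For large $d$ this implies $|\langle g,v\rangle|\le\delta^2\sqrt d$.

*Gain in one step.* Consider
$$\varphi(\theta)=F(t_i-\theta^2/2,\ x+\theta v),\qquad0\le\theta\le\delta.$$
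We have $\varphi'(0)=\langle g,v\rangle$ and $\varphi''(0)=v^{\mathsf T}H(t_i,x)v$. With $w=(-\theta,v)$ and $w'=(-1,0)$,
$$\varphi'''=\nabla^3F[w,w,w]+3\nabla^2F[w,w'],$$
so $|\varphi'''|\le8M\sqrt d$. Taylor's theorem yields
$$F(t_{i+1},\pi_{i+1}(\omega))\ge F(t_i,\pi_i(\omega))+\Big(\frac{\delta^2}2\sigma(t_i)\gamma(k/d)-6\delta^3M\Big)\sqrt d.$$

*Total gain.* Initially $F(\tau,\pi_0(\omega))\ge-e^{-s_-\tau}M\sqrt d\ge-\delta M\sqrt d$. By (2.1) and monotonicity of $\sigma$,
$$\sum_{i<N}\frac{\delta^2}2\sigma(t_i)=\tfrac12\mathsf{ALG}+O(\delta).$$
The accumulated error is $6N\delta^3M\sqrt d=12\tau\delta M\sqrt d$. Since $\tau\le C\log(1/\delta)$ and $M\le C\sqrt{\log(1/\delta)}$, summing over $i$ proves the proposition. ∎

*Proof of Theorem 1.* Choose $\delta$ so that the error in Proposition 2.6 is at most $\varepsilon$. For $1\le k\le d-k_0$, apply that proposition to the map from Lemma 2.4(a). Homotopic maps agree on homology, so $\iota_k(\ell)$ is onto at $\ell=(\frac12\mathsf{ALG}\,\gamma(k/d)-\varepsilon)\sqrt d$ with probability tending to $1$. This is the lower bound.

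Now let $k_0\le k\le d-1$. Apply the lower bound to $-f_L$ in degree $d-k$, and use $\gamma(1-k/d)=-\gamma(k/d)$. With probability tending to $1$, every class in $H_{d-k}(\mathbb T_L)$ has a representative in
$$\big\{f_L\le(\tfrac12\mathsf{ALG}\,\gamma(k/d)+\varepsilon)\sqrt d\big\}.$$
A $k$-cycle in $\{f_L\ge\ell\}$, for any larger level $\ell$, is disjoint from all these representatives. Its intersection number with every $(d-k)$-class therefore vanishes. The intersection pairing on the torus is nondegenerate, so $\iota_k(\ell)=0$. ∎

*Proof of the lower bound in Theorem 2(a).* Apply Proposition 2.6 with $k=1$ to the path from Lemma 2.4(b). The resulting path is still unbounded, since it has moved by at most $R$. Let $d\to\infty$, so that $\gamma(1/d)\to2$, and then let $\delta\to0$. ∎

**Remark 2.1.** The proof gives $\varepsilon=O(k_0^{-1/2}\log^2k_0)$ in Theorem 1. The restriction on $k$ enters only through the Hoffman–Wielandt step. A bounded number of outlying Hessian eigenvalues is only exponentially unlikely, so such outliers may be common enough to matter.

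## 3 Extensions

### 3.1 Upper Bounds for Ordinary Percolation

We use trees with $R=1$. Suppose $\{f\ge\ell\}$ has an unbounded component. For all large $n$, Proposition 2.3(a) gives a tree of height $n$, rooted in $B(0,2\rho_n)$, and points $p_v$ within distance $1$ of its leaves, such that
$$\ell\le2^{-n}\sum_vf(p_v).\tag{3.1}$$
There are at most $5^d$ possible roots. By Borel–Cantelli, almost surely the conclusion of Proposition 2.3(b) holds at all of them for all large $n$. All constants in this subsection are universal.

*Proof of the upper bound in Theorem 2(a).* Rescale so that $s_+=1$. Let $\nu_j$ be the restriction of $\nu$ to $(400^{-j-1},400^{-j}]$, and let $m_j$ be its mass. Write $f=\sum_jf_j$ as the corresponding finite sum of independent fields, omitting terms with $m_j=0$.

The field $\tilde f_j(x)=f_j(20^jx)/\sqrt{m_j}$ belongs to our class with spectrum in $[1/400,1]$. So Lemma 2.1, with $\tau=0$, applies to it with universal constants.

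By (2.3), each $p_v$ lies within $5\cdot20^j$ of the ancestor of $v$ at height $j$. The vertices of height at least $j$, scaled by $20^{-j}$, form a tree of height $n-j$. Apply Proposition 2.3(b) to this tree, with $\mathcal Y=20^{-j}\mathcal N_j$, $\rho=1$ and $U(y)=\sup_{B(y,5)}\tilde f_j$. Almost surely, for all large $n$,
$$2^{-n}\sum_vf_j(p_v)\le C\sqrt{m_jd}.$$
Together with (3.1), this gives $\ell_c\le C\sqrt d\sum_j\sqrt{m_j}$.

For $t\in[400^j,2\cdot400^j]$ we have $\xi''(t)\ge m_j400^{-2j-2}e^{-2}$. These intervals are disjoint, so
$$\mathsf{ALG}\ge\frac1{400e}\sum_j\sqrt{m_j}.$$
The claimed bound follows. ∎

*Proof of Theorem 2(b).* Take $\mathcal L_1(y)=\{f(x):|x-y|\le5\}$, let $\mathcal L_2(y)$ be empty, and put $U(y)=\sup_{B(y,5)}f$. Since $\xi(t)\le e^{-t}$, condition (2.2) holds with a universal constant.

Cover $B(y,5)$ by at most $(1+10e^{\kappa/2})^d$ balls of radius $e^{-\kappa/2}$. We have $\mathbb E(f(x)-f(x'))^2\le e^\kappa|x-x'|^2$. By Sudakov–Fernique, the supremum of $f$ on each small ball has expectation at most $\sqrt d$. These suprema are $1$-subgaussian about their means, so
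$$\mathbb EU(y)\le\sqrt d+\sqrt{2d\log(1+10e^{\kappa/2})}\le(\sqrt\kappa+C)\sqrt d.$$
Proposition 2.3(b) with $\mathcal Y=\mathcal N_0$, together with (3.1), gives $\ell_c\le(\sqrt\kappa+C)\sqrt d$.

For the bound on $\mathsf{ALG}$, write
$$\xi''(t)=\frac{I(t)}{\kappa t^2},\qquad I(t)=\int_t^{te^\kappa}ue^{-u}\,du\in[0,1].$$
Using $\sqrt I\ge I$ and Fubini's theorem,
$$\mathsf{ALG}\ge\kappa^{-1/2}\int_0^\infty I(t)\,\frac{dt}t=\sqrt\kappa.\qquad∎$$

### 3.2 Monochromatic Waves

Percolation of random waves is delicate because their correlations oscillate and decay slowly. Their closeness to the Bargmann–Fock field in high dimension was used to study nodal sets in [Riv21]. Our argument applies to them directly, since (2.2) allows slow decay and correlations of either sign.

*Proof of Theorem 2(c).* Assume $d\ge10$, and scale so that the frequency $\zeta$ is uniform on the sphere of radius $\sqrt d$. Then $\Delta f=-df$. Define
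$$F(t,x)=e^{-t}f(x),\qquad\sigma(t)=e^{-t},\qquad s_-=s_+=1.$$
Then (2.1) holds with $\mathsf{ALG}=2$. Subsections 2.3 and 2.4 use only (2.1), parts (a) and (b) of Lemma 2.1, and (2.4). We check the last three.

The matrix $H(t,x)$ is $e^{-t}$ times the traceless part of $\nabla^2f(x)$. Since
$$\mathbb E\zeta_i\zeta_j\zeta_k\zeta_l=\frac d{d+2}(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}),$$
it has the law of $e^{-t}\sqrt{d/(d+2)}\,\big(G-(\operatorname{tr}G/d)I\big)$. So (2.4) follows from (1.1). Directional derivatives of $f$ of order at most four have bounded variance, and Lemma 2.1(b) follows from Dudley's bound as before.

It remains to prove (2.2). Each variable in $\mathcal L_1(y)\cup\mathcal L_2(y)$ is a constant-coefficient differential operator applied to $f$ at a point of $B(y,5)$. Its symbol is a polynomial $P(\zeta)$ of degree at most three with $\mathbb E|P(\zeta)|^2\le C$. For two such variables whose locations differ by a vector $r$ along the first axis, the covariance is
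$$\mathbb E\big[P(\zeta)\overline{P'(\zeta)}e^{i|r|\zeta_1}\big]=\int q(u)\,\psi_d(u)\,e^{i|r|u}\,du.$$
Here $\psi_d(u)=c_d(1-u^2/d)_+^{(d-3)/2}$ is the density of $\zeta_1$, and $q(u)=\mathbb E[P\overline{P'}\mid\zeta_1=u]$ is a polynomial of degree at most six.

By Cauchy–Schwarz, $\int|q|\psi_d\le C$. The density $\psi_d$ is bounded below on $[-1,1]$ uniformly in $d$, so the coefficients of $q$ are bounded. Moreover $\psi_d(u)+|\psi_d'(u)|\le C(1+|u|)e^{-u^2/4}$. One integration by parts now bounds the covariance by $C/(1+|r|)$. Rotational invariance handles other directions of $r$, which proves (2.2).

The lower bound on $\ell_c$ follows from Lemma 2.4(b) and Proposition 2.6. The upper bound follows from (3.1) and Proposition 2.3(b), with $U(y)=\sup_{B(y,5)}f$. ∎

## A Tree Estimates: Proof of Proposition 2.3

*Proof of (a).* We build the tree downward from the root. Suppose a vertex $x$ at height $m\ge1$ is within $\rho_m$ of a point $p'\in\mathcal C$. The set $\mathcal C$ is connected and has diameter greater than $4\rho_m$, so it contains a point $p''$ with $|p''-x|=2\rho_m$. Then $|p'-p''|\ge\rho_m$.

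Choose the children $x',x''\in\mathcal N_{m-1}$ within $\rho_{m-1}=\rho_m/20$ of $p'$ and $p''$ respectively. They satisfy Definition 2.2, and each is within $\rho_{m-1}$ of a point of $\mathcal C$. Induction completes the construction. ∎

*Proof of (b).* We first count configurations. By comparing volumes, each child of a given vertex has at most $121^d$ possible positions. Each $y_v$ has at most $(1+4R/\rho)^d$ possible positions. So the number of configurations with a given root is at most
$$\exp\big(Cd\,2^n\log(2R/\rho)\big).\tag{A.1}$$

Fix one configuration. Suppose the lowest common ancestor of two leaves $v,v'$ has height $m\ge1$. By Definition 2.2 and (2.3),
$$|y_v-y_{v'}|\ge0.9\rho_m-2\cdot\tfrac{60}{19}\rho_{m-1}-4R\ge\rho_m/4.$$
For each $v$ there are $2^{m-1}$ such leaves $v'$. On the torus, all the points $y_v$ are within distance $L/4$ of one another, so (2.2) applies to every pair.

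Choose $Z_v\in\pm\mathcal L_i(y_v)$ for $v$ in any subset of the leaves, with the same $i$ throughout. By (2.2),
$$\mathbb E\Big(\sum_vZ_v\Big)^2\le C2^n\Big(1+\sum_{m\ge1}\frac{2^{m-1}}{1+20^m/4}\Big)\le C2^n.$$
By the triangle inequality in $L^2$, the same bound holds with a larger constant when $i$ depends on $v$.

Realize all the variables through one isonormal Gaussian process. A Cameron–Martin shift $h$ changes a variable $Z$ by $\langle Z,h\rangle$. It therefore changes $\sum_vU(y_v)$ by at most
$$\sum_v\sup_{Z\in\mathcal L_1(y_v)\cup\mathcal L_2(y_v)}|\langle Z,h\rangle|=\sup_{(Z_v)}\Big\langle\sum_vZ_v,h\Big\rangle\le C2^{n/2}\|h\|,$$
where the second supremum allows both signs. Gaussian concentration gives
$$\mathbb P\Big[2^{-n}\sum_vU(y_v)>A+b\Big]\le\exp(-c2^nb^2).$$
Take $b=C'\sqrt{d\log(2R/\rho)}$ with $C'$ sufficiently large. A union bound using (A.1) finishes the proof. ∎
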